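\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\title{On the total $\sigma_2$-curvature and the topology of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}
\begin{abstract}
We prove that a closed four-manifold with positive Yamabe constant and total $\sigma_2$-curvature $\kappa>0$ has Betti numbers and Weyl energy at most $C\kappa^{-p}$, with universal constants $C$ and $p$. The main ingredient is a volume estimate for metrics with Schouten tensor in $\bar\Gamma_2$ which is uniform under collapse: at an interior point of a minimizing geodesic, the volume ratio of a shrinking ball grows at a definite polynomial rate until it is almost Euclidean. It rests on local estimates which use only the sign of $\sigma_2$ and on two Liouville type theorems for limit spaces.
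\end{abstract}
\maketitle

\section{Introduction}

The $\sigma_k$-Yamabe and $\sigma_k$-Nirenberg problems ask for a conformal metric whose Schouten tensor has prescribed $k$-th elementary symmetric function. Li, Lu and Lu \cite{LLL} proved existence and compactness theorems for the $\sigma_2$-Nirenberg problem on $\mathbb S^2$, in part as a model for higher dimensions. For recent progress there, see \cite{CGW,DLW}. These results start from a metric whose Schouten tensor lies in the positive cone. On a surface, the Gauss--Bonnet formula determines the topology of the underlying manifold. In this paper we study the topology in dimension four.

On $(M^4,g)$, let
\[
A=\tfrac12\big(\Ric-\tfrac R6g\big),\qquad J=\operatorname{tr}A=\tfrac R6,\qquad
\sigma_2(A)=\tfrac12(J^2-|A|^2)=\tfrac18\big(\tfrac13R^2-|\Ric|^2\big).
\]
If $M$ is closed, $\kappa=\int_M\sigma_2(A)$ is a conformal invariant, and
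\begin{equation}\label{CGB}
8\pi^2\chi(M)=\tfrac14\int_M|W|^2+4\kappa .
\end{equation}
When the Yamabe constant is positive, $\kappa\le4\pi^2$ by Gursky \cite{Gu}. Chang, Gursky and Yang \cite{CGY1,CGY2} proved that a conformal class contains a solution of
\begin{equation}\label{eqn}
\sigma_2(A)=1,\qquad R>0,
\end{equation}
if and only if its Yamabe constant and $\kappa$ are both positive. The topology of such manifolds is understood when the Weyl energy is small compared with $\kappa$, see \cite{CGY3}. A finiteness theorem for Bach-flat metrics with bounded Weyl energy was proved in \cite{CQY}.

Our main theorem makes no assumption on the Weyl tensor. Manifolds are connected, and homology has real coefficients.

\begin{theo}\label{main}
There are universal constants $C$ and $p$ such that every closed four-manifold $(M,g)$ with positive Yamabe constant and $\kappa>0$ satisfies
\[
\sum_jb_j(M)+\int_M|W|^2\le C\kappa^{-p}.
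\]
\end{theo}

\begin{coro}
Let $K$ be a positive function on a closed four-manifold $M$. Every metric with $\sigma_2(A)=K$ and $R>0$ satisfies $\int_MK\,dV\le C\chi(M)^{-1/p}$.
\end{coro}

\begin{rema}
No bound independent of $\kappa$ is possible, since infinitely many four-manifolds carry positive Einstein metrics \cite{Oz}. Our proof uses compactness, and it gives neither a numerical value of $p$ nor the optimal one.
\end{rema}

We call $(M^4,g)$ \emph{admissible} if it is complete and oriented, $R\ge0$ and $\sigma_2(A)\ge0$. Theorem \ref{main} is deduced from the following result.

\begin{theo}\label{betti}
There are universal constants $C$ and $p$ such that every closed admissible four-manifold satisfies
\[
\sum_jb_j(M)\le C\Big(\frac{\diam(M)^4}{\Vol(M)}\Big)^p.
\]
\end{theo}

The closest earlier result is the finiteness theorem of Cheeger and Naber \cite{CN} for four-manifolds with $|\Ric|\le3$, bounded diameter and volume bounded below. Its dependence on the volume is not explicit. Admissible metrics have $\Ric\ge0$, but they obey no upper Ricci bound. Under $\Ric\ge0$ alone, the Betti numbers are not bounded by any function of $\diam^4/\Vol$, by Perelman's examples \cite{Pe}.

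Polynomial dependence requires an estimate which does not deteriorate under collapse. Let $\V(x,r)$ be the volume of $B_r(x)$ divided by that of a Euclidean ball of radius $r$.

\begin{theo}\label{growth}
For each $\epsilon>0$ there are $c,\gamma>0$ with the following property. If $M$ is admissible and $y$ is the midpoint of a minimizing geodesic of length $2s$, then
\[
\V(y,r)\ge\min\big\{1-\epsilon,\ c\,(s/r)^\gamma\,\V(y,s)\big\}\qquad\text{for }0<r\le s .
\]
\end{theo}

We now describe the proofs. Comparison with a scalar flat conformal metric gives higher integrability in almost Euclidean balls. Blowing up along a slice, as in \cite{CN}, we then show that every limit space which splits off $\R^2$ is flat and has no boundary. If Theorem \ref{growth} fails, we obtain a limit cone which splits off a line. It is excluded by the previous step and the Gauss--Bonnet formula, unless it is a half-plane. In that case the collapsed fibres are coarsely circles or tori outside a set of small capacity. We construct an almost harmonic one-form along these fibres, and it contradicts the Bochner formula. Theorem \ref{betti} follows by an induction on the volume ratio, using Gromov's covering method \cite{Gr}.

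Section \ref{pre} collects known results, and Section \ref{local} contains the local estimates. The Liouville type theorems and Theorem \ref{growth} are proved in Sections \ref{liou} and \ref{half}. Theorems \ref{betti} and \ref{main} are proved in Section \ref{top}. Two calculus lemmas are given in Appendix \ref{app}.

\section{Preliminaries}\label{pre}

Let $\lambda_1\le\dots\le\lambda_4$ be the Ricci eigenvalues of an admissible metric. From $|\Ric|^2\ge\lambda_1^2+\frac13(R-\lambda_1)^2$ and $\lambda_3+\lambda_4\le\sqrt2\,|\Ric|$ we obtain
\begin{equation}\label{alg}
\Ric\ge0,\qquad \lambda_1R\ge12\sigma_2(A),\qquad\lambda_1+\lambda_2\ge J,\qquad |A|\le J .
\end{equation}

We write $a\lesssim b$ for $a\le Cb$. We denote by $\Psi$ a quantity which tends to zero with the small parameters of the statement at hand, and by $\M$ the maximal operator. We freely use the consequences of $\Ric\ge0$ which need no volume bound: volume comparison, the segment and Poincar\'e inequalities, the maximal theorem, the John--Nirenberg inequality, and the gradient estimate for functions with bounded Laplacian. For compactly supported one-forms, the Bochner formula gives
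\begin{equation}\label{gaff}
\int|\nabla\beta|^2\le\int|d\beta|^2+|\dv\beta|^2 .
\end{equation}

A harmonic map $u:B_r(x)\to\R^k$ is \emph{$\epsilon$-splitting} if $|\nabla u^a|\le1+\epsilon$ and
\[
\fint_{B_r(x)}|g^{ab}-\delta^{ab}|^2+r^2|\nabla^2u|^2\le\epsilon^2,\qquad g^{ab}:=\langle\nabla u^a,\nabla u^b\rangle .
\]
Limits are pointed measured Gromov--Hausdorff limits with normalized measures, and we pass to subsequences without comment. The following facts hold for complete four-manifolds with $\Ric\ge0$.

\smallskip
\noindent\textbf{(F1)} \cite{CC1,CC2,AH}. Splitting maps to $\R^k$ exist on balls close to a product $\R^k\times Z$, and conversely. Rellich's theorem holds along convergent sequences. Harmonic functions on a limit are locally strong $H^1$ limits of harmonic functions.

\smallskip
\noindent\textbf{(F2)} \cite{Gi,KL,CC2,LS}. If $\R^2\times Z$ is a limit, then $Z$ is a point, a one-manifold possibly with boundary, or an Alexandrov surface of nonnegative curvature without boundary. In the last case the convergence is noncollapsed. If $Z$ is a circle or a flat torus, its measure is uniform.

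\smallskip
\noindent\textbf{(F3)} Slicing theorem \cite{CN}. If $u:B_2\to\R^2$ is $\epsilon$-splitting, then the following holds for all $s$ in the unit disc outside a set of measure $\Psi$. The slice $u^{-1}(s)$ is nonempty, and for each $x\in u^{-1}(s)\cap B_1$ and $r\le1/4$ there is $T\in GL(2)$ such that $Tu$ is $\Psi$-splitting on $B_r(x)$.

\smallskip
\noindent\textbf{(F4)} \cite{CC2,CJN}. If $\V(x,100)\ge1-\epsilon$, every ball $B\subset B_{20}(x)$ is $\Psi$-close to a Euclidean ball at its own scale, and is contractible in $2B$. If also $y:B_{10}(x)\to\R^4$ is $\epsilon$-splitting, then for each ball $B\subset B_5(x)$ there is $T_B\in GL(4)$ such that $T_By$ is $\Psi$-splitting on $B$.

\smallskip
\noindent\textbf{(F5)} \cite{CC1,DG,Ke}. If $\V(y_i,1/L)/\V(y_i,L)\to1$ for every $L$, the limit is a metric cone with vertex $y=\lim y_i$, and its measure is homogeneous of degree four. On annuli there are uniformly Lipschitz functions $w_i\to d(y,\cdot)^2$ with $\Delta w_i=8$ and $\nabla^2w_i-2g_i\to0$ in $L^2$. If the limit contains a line through $y$, it is $\R\times C(Y)$, where $Y$ is a point or an $RCD(1,2)$ space. In particular $Y$ is a point, $Y$ is an interval, or the convergence is noncollapsed.

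\section{Local estimates}\label{local}

\subsection{An integral estimate for the scalar curvature}

We use the divergence structure of $\sigma_2$, as in \cite{CGY1}, and the relation between Ricci curvature and the $n$-Laplacian, as in \cite{MQ}.

\begin{lemm}\label{cacc}
Let $M$ be admissible, with $r^2\fint_{B_r(x)}J\le K$ for all $B_r(x)\subset B_4$. There are $a,C>0$, depending only on $K$, and a function $\varphi$ on $B_4$ with $J=\Delta\varphi+|\nabla\varphi|^2$, such that the following hold.

\noindent{\rm(i)} On balls $B_r(x)$ with $x\in B_3$ and $r\le1/4$, we have $r^2\fint|\nabla\varphi|^2\le C$, and $\varpi=e^{a\varphi}$ is an $A_2$ weight with constant $C$. Moreover,
\[
\fint_{B_3}\varpi|\nabla\varphi|^4+|\nabla\varphi|^3+\varpi+\varpi^{-3}\le C .
\]
{\rm(ii)} Let $X^1,X^2$ be vector fields with $|X^b|\le K$. Let $0\le\chi\le1$, and assume that $|X^1\wedge X^2|\ge1/K$ wherever $\chi<1$. Then
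\[
\fint_{B_1}J\lesssim\sum_b\fint_{B_2}\Ric(X^b,X^b)+\Big(\fint_{B_2}|\nabla\chi|^2\Big)^{1/2}+\Big(\fint_{B_2}\chi\Big)^{1/3}.
\]
\end{lemm}

\begin{proof}
Let $e^\varphi$ be a positive solution of $\Delta e^\varphi=Je^\varphi$ in $B_4$. Testing the equation for $\varphi$ with squares of cut-off functions gives $r^2\fint|\nabla\varphi|^2\le C$ on interior balls, so $\varphi$ is bounded in $BMO$. Since $e^\varphi$ is subharmonic, the John--Nirenberg and mean value inequalities allow us to add a constant so that $\varphi\le0$ on $B_{7/2}$ and its mean is at least $-C$. For small $a$, the assertions about $\varpi$ alone follow.

The Schouten tensor of $e^{2\varphi}g$ is
\[
\hat A=A-\nabla^2\varphi+d\varphi\otimes d\varphi-\tfrac12|\nabla\varphi|^2g,
\]
and it is trace free. The transformation law of $\sigma_2$ reads
\begin{equation}\label{c1}
\sigma_2(A)+\tfrac12|\hat A|^2=\dv\Big(\tfrac12(Jg-A-\hat A)\nabla\varphi+\tfrac14|\nabla\varphi|^2\nabla\varphi\Big).
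\end{equation}
Since $2A+Jg=\Ric\ge0$, the definition of $\hat A$ also gives
\begin{align}
\dv(|\nabla\varphi|^2\nabla\varphi)&=(\Ric-2\hat A)(\nabla\varphi,\nabla\varphi)\ge-2|\hat A||\nabla\varphi|^2,\label{c2}\\
\dv(|\nabla\varphi|\nabla\varphi)&\ge|\nabla\varphi|\big(\tfrac12J-|\hat A|-\tfrac12|\nabla\varphi|^2\big).\label{c3}
\end{align}
Let $\eta$ be a cut-off function for $B_3$ in $B_{7/2}$. Set $I_1=\fint\eta^4|\hat A|^2$ and $I_2=\fint\eta^4\varpi|\nabla\varphi|^4$. Testing \eqref{c2} with $\eta^4\varpi$ gives $I_2\lesssim1+I_1$. H\"older's inequality gives $\fint\eta^3|\nabla\varphi|^3\lesssim I_2^{3/4}$. Testing \eqref{c1} with $\eta^4$ and then \eqref{c3} with $\eta^3$, we obtain
\[
I_1\lesssim\fint\eta^3\big(J+|\hat A|+|\nabla\varphi|^2\big)|\nabla\varphi|\lesssim1+I_1^{1/2}+I_2^{3/4}.
\]
This proves (i).

By \eqref{alg}, $(1-\chi)J\lesssim\sum_b\Ric(X^b,X^b)$. For a cut-off function $\eta$ of $B_1$ in $B_2$,
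\[
\int\eta\chi J=\int\eta\chi|\nabla\varphi|^2-\langle\nabla\varphi,\nabla(\eta\chi)\rangle .
\]
So (ii) follows from the $L^3$ bound on $\nabla\varphi$.
\end{proof}

\subsection{Higher integrability in almost Euclidean balls}

\begin{prop}\label{reg}
There is $\epsilon_0>0$ with the following property. Let $M$ be admissible, $\V(x_0,100)\ge1-\epsilon_0$, and let $y:B_{10}(x_0)\to\R^4$ be $\epsilon_0$-splitting. Then the hypothesis of Lemma \ref{cacc} holds with a universal $K$, and $dy$ is invertible on $B_3$. If $\Gamma$ is the difference between $\nabla$ and the flat connection $\nabla^0$ of the coordinates $y$, then
\[
\int_{B_1}|\Gamma|^3+|\det dy|^{-100}\le C .
\]
\end{prop}

\begin{proof}
\emph{Step 1.} We claim that $r^2\fint_{B_r(x)}J\le\Psi$ for dyadic $r\le2^{-5}$ and $x\in B_{6-20r}$. This holds for very small $r$ by smoothness. Suppose it holds, with $\Psi\le1$, at all smaller dyadic radii. By covering, the hypothesis of Lemma \ref{cacc} holds on $B_{4r}(x)$ with a universal $K$. Apply part (ii) to the gradients of a $\Psi$-splitting map to $\R^2$ on this ball, with $\chi=\min\{1,10|g^{ab}-\delta^{ab}|\}$. The Ricci term is small by the Bochner formula, and the claim follows by induction. By covering again, it holds for all balls in $B_4$.

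\emph{Step 2.} By (F4), on each ball $B\subset B_5$ the function $\log|\det dy|$ is within $\Psi$ of a constant, outside a subset of relative measure $\Psi$. The median form of the John--Nirenberg inequality gives
\[
\fint_B|\det d(T_By)|^{-100}\le C\qquad\text{for }B\subset B_4 .
\]
In particular the smooth function $\det dy$ has no zeros. We have $|\Gamma|\lesssim|\nabla^2(T_By)|/|\det d(T_By)|$ on $B$. Hence $r\fint_{B_r(x)}|\Gamma|\le\Psi$.

\emph{Step 3.} Let $e_a$ be the orthonormal frame obtained from $\nabla y^a$ by the Gram--Schmidt process, so that $|\nabla e_a|\lesssim|\Gamma|$. Define one-forms $S_{ab}(X)=(\nabla^0_Xg)(e_a,e_b)$. Then $|S|$ is comparable to $|\Gamma|$. The flatness of $\nabla^0$ and the formula for the Ricci tensor in harmonic coordinates give
\[
dS_{ab}=O(|\Gamma|^2),\qquad\dv S_{ab}=-2\Ric(e_a,e_b)+O(|\Gamma|^2).
\]
The constants are universal, because a constant triangular change of $y$ makes $dy$ orthonormal at a given point and changes none of these objects.

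By the Green function estimates, there are $q_{ab}$ with $\Delta q_{ab}=-2\Ric(e_a,e_b)$ in $B_{3/2}$ and
\[
|\nabla q_{ab}|(x)\lesssim P(x):=\int_{B_2}J\,d(x,\cdot)^{-3}.
\]
Step 1 gives $r\fint_{B_r(x)}P\le\Psi$. Lemma \ref{cacc} gives $r\fint_{B_r(x)}J\lesssim(\fint_{B_{2r}(x)}|\nabla\varphi|^2)^{1/2}$. The Muckenhoupt--Wheeden inequality \cite{MW,PW} bounds a Riesz potential by the fractional maximal function in $L^4(\varpi)$, and $\M$ is bounded on $L^2(\varpi)$. Therefore $\int_{B_2}\varpi P^4\le C$.

Set $S'=S-dq$. In $B_{3/2}$ we have $|dS'|+|\dv S'|\lesssim|S'|^2+P^2$ and $r\fint_{B_r(x)}|S'|\le\Psi$. Let $\zeta$ be a cut-off function for $B_1$ in $B_{5/4}$, and let $f=\zeta^2|S'|$. By \eqref{gaff} applied to $\zeta^2\varpi^{1/2}S'$, and Lemma \ref{cacc}(i),
\begin{equation}\label{w1}
\int\varpi|\nabla f|^2\lesssim1+\int\varpi\zeta^4|S'|^4 .
\end{equation}
We now use Hedberg's interpolation argument. For $r\le c\,\zeta(x)$, the Poincar\'e inequality gives
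\[
f(x)\lesssim r\,\M|\nabla f|(x)+\Psi\,\zeta(x)^2/r .
\]
Optimizing in $r$ yields $\zeta^2|S'|^2\lesssim1+\Psi\,\M|\nabla f|$. Square this, integrate against $\varpi$, and use \eqref{w1}. For small $\epsilon_0$ we obtain $\int\varpi\zeta^4|S'|^4\le C$. Thus $\int_{B_1}\varpi|\Gamma|^4\le C$, and H\"older's inequality completes the proof.
\end{proof}

\begin{coro}\label{flat}
Let $\R^2\times Z$ be a noncollapsed limit of admissible manifolds. Then $Z$ is flat near each point whose cone angle is sufficiently close to $2\pi$.
\end{coro}

\begin{proof}
Let $u_i$ be splitting maps converging to the projection on $\R^2$. After a fixed rescaling, (F1) allows us to complete $u_i$ to a map as in Proposition \ref{reg} whose third component $f_i$ converges to a harmonic function $f$ on a ball of $Z$. By Lemma \ref{cacc}(ii), $J\to0$ in $L^1$.

The functions $\langle\nabla f_i,\nabla u_i^a\rangle$ tend to zero in $L^2$, and their Laplacians equal $2\dv(\nabla^2u_i^a(\nabla f_i))$. So they tend to zero in $H^1_{loc}$, and $\nabla^2f_i(\nabla u_i^a)\to0$ in $L^2_{loc}$. Now
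\[
\Delta\log|\nabla f_i|=\frac{\Ric(\nabla f_i,\nabla f_i)}{|\nabla f_i|^2}+\frac{|\nabla^2f_i|^2-2|\nabla|\nabla f_i||^2}{|\nabla f_i|^2}.
\]
The last numerator vanishes for a trace free Hessian supported on a two-plane containing the gradient. Hence the last term tends to zero in measure. It is $O(|\Gamma|^2)$, so it tends to zero in $L^1$ by Proposition \ref{reg}. Since $\log|\nabla f_i|$ is bounded in $H^1$, its limit $\log|\nabla f|$ is harmonic.

In isothermal coordinates \cite{Re}, the metric of $Z$ is $e^{2\ell}|d\zeta|^2$ with $\ell$ superharmonic, and $f=\operatorname{Re}F$ with $F$ holomorphic. Then $\ell=\log|F'|-\log|\nabla f|$ is also subharmonic. So $\ell$ is harmonic.
\end{proof}

\section{Liouville type theorems for limit spaces}\label{liou}

\subsection{Limits which split off a plane}

Let $\mathcal F$ consist of the point, the line, the circles, and the complete orientable flat surfaces. This family is closed under scaling and under pointed limits.

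\begin{theo}\label{two}
If $\R^2\times Z$ is a limit of admissible manifolds, collapsed or not, then $Z\in\mathcal F$.
\end{theo}

\begin{proof}
Fix a small $\epsilon$. Call $(x,r)$ \emph{almost flat} if $B_{r/\epsilon}(x)$ is $\epsilon r$-close, as a pointed space, to a ball in $\R^2\times Z'$ for some $Z'\in\mathcal F$.

We first note that $Z\in\mathcal F$ if every point of $\R^2\times Z$ is almost flat at all sufficiently small scales. Indeed, if $Z$ is one-dimensional, it has no endpoint. If it is two-dimensional, its cone angles are close to $2\pi$, so it is flat by Corollary \ref{flat}. It is then orientable, since compact regions of a smooth noncollapsed limit embed in the approximating manifolds \cite{CC2}.

Fix any base point, and let $u_i:B_2\to\R^2$ be splitting maps converging to the projection. Apply (F3) on $B_2$ and on $B_{1/4}$. We find regular values $s_i\to0$ such that $S_i=u_i^{-1}(s_i)$ meets $B_{1/4}$ and has the property in (F3), with errors tending to zero. For $x\in S_i$, let $T_{x,r}$ normalize the mean of $(g^{ab})$ on $B_r(x)$ to the identity. Call $(x,r)$ \emph{good} if it is almost flat and
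\begin{equation}\label{dense}
d(y,S_i)\le r/10\quad\text{whenever }y\in B_r(x)\text{ and }|T_{x,r}(u_i(y)-s_i)|\le r/100 .
\end{equation}
Let $r_i(x)$ be the supremum of those $r\le1/100$ for which all $(x,r')$ with $r'\le r$ are good. For fixed $i$, smoothness shows that $r_i$ is locally bounded below.

Suppose that $\inf_{S_i\cap B_{1/2}}r_i\to0$. By the usual point selection, there are $x_i\in S_i\cap B_{3/4}$ and $L_i\to\infty$ such that $\rho_i=r_i(x_i)\to0$ and $r_i\ge\rho_i/2$ on $S_i\cap B_{L_i\rho_i}(x_i)$. Rescale by $\rho_i^{-1}$. By (F3), the limit is some $\R^2\times Z'$, and $S_i$ converges to a nonempty closed subset $S$ of $\{0\}\times Z'$.

If $S$ were a proper subset, some $y\in\{0\}\times Z'$ would be at distance $r\in(0,1/8)$ from $S$. Then \eqref{dense}, at a nearest point and at scale $2r$, would give $r\le r/5$. So $S=\{0\}\times Z'$. Consequently every point of the limit is almost flat at small scales, and $Z'\in\mathcal F$. But then $(x_i,r)$ is good for $\rho_i/2\le r\le2\rho_i$ and large $i$, contrary to the definition of $\rho_i$.

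Thus $r_i\ge c>0$ on $S_i\cap B_{1/2}$. As before, \eqref{dense} shows that the limit of $S_i$ contains $(\{0\}\times Z)\cap B_{1/2}$. So the base point is almost flat at small scales. Since it was arbitrary, $Z\in\mathcal F$.
\end{proof}

\subsection{Cones which split off a line}

\begin{theo}\label{cone}
Let $M_i$ be admissible, and let $y_i$ be midpoints of minimizing geodesics whose lengths tend to infinity. If $\V(y_i,1/L)/\V(y_i,L)\to1$ for every $L$, then $\V(y_i,1)\to1$.
\end{theo}

\begin{proof}
By (F5), the limit is $\R\times C(Y)$. Let $z$ be the coordinate on $\R$ and $r$ the radial coordinate on $C(Y)$. From now on we omit the index $i$, and also write $z$ for the approximating harmonic functions.

We have $\Delta(w-4z^2)=8(1-|\nabla z|^2)\to0$ in $L^2$. Let $v$ be the harmonic replacement of $w-4z^2$ on a large annulus. Set $u=(z,v)$ and $X^a=\nabla u^a$. On smaller annuli the $X^a$ are bounded, $v\to r^2-3z^2$, and by \eqref{gaff}
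\begin{equation}\label{h}
h:=|\nabla^2z|+|\nabla^2v-2g+8\,dz\otimes dz|\longrightarrow0\quad\text{in }L^2 .
\end{equation}
On $M_i$ we put $r=(v+3z^2)^{1/2}$ away from the axis. The differences between $g^{11},g^{12},g^{22}$ and $1,-6z,4r^2+36z^2$ tend to zero in $L^2$, and hence in $H^1$ by \eqref{h}. Since $\Ric(X^a)=\dv\nabla^2u^a$, integration by parts and \eqref{h} give $\Ric(X^a,X^a)\to0$ in $L^1_{loc}$.

If $Y$ is an interval, the limit has a tangent cone $\R^2\times[0,\infty)$, contrary to Theorem \ref{two}. The case in which $Y$ is a point is excluded in Section \ref{half}. So the convergence is noncollapsed.

By Theorem \ref{two}, all tangent cones off the axis are $\R^4$. Cover the region $\{|z|\le1,\ 1\le r\le2\}$ by finitely many small balls on which a linear image of $u$ is part of a map as in Proposition \ref{reg}. On this region $\omega=dz\wedge dv$ does not vanish, and
\begin{equation}\label{int}
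\int|\nabla^2u|^3+|\omega|^{-100}\le C,\qquad\int J\to0,
\end{equation}
the latter by Lemma \ref{cacc}(ii). So $u$ is a proper submersion there. Its fibres are closed orientable surfaces with a common Euler characteristic $\chi_i\in2\mathbb Z$. If $K$ is their Gauss curvature and $\phi\ge0$ is a test function on the base, then
\[
2\pi\chi_i\int_{\R^2}\phi=\int\phi(u)K|\omega|\,dV .
\]

By the Gauss equation, $K$ is the sum of an extrinsic term, the sectional curvature of the normal plane, and $O(|\Ric|)$. The extrinsic term is $O(|\nabla^2u|^2|\omega|^{-2})$, and it converges to $r^{-2}$ in measure by \eqref{h}. The sectional curvature of the normal plane is $\langle \mathrm{Rm}(X^2,X^1)\nabla z,X^2\rangle|\omega|^{-2}$. Write $\mathrm{Rm}(\cdot,\cdot)\nabla z$ as the exterior covariant derivative of $\nabla^2z$ and integrate by parts. The contribution of this term is then at most
\[
C\int|\nabla^2z|\,(1+|\nabla^2u|)\,|\omega|^{-2}\longrightarrow0 .
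\]
By \eqref{int} we may pass to the limit, and we obtain $2\pi\chi_i\to\operatorname{Area}(Y)$. Since $0<\operatorname{Area}(Y)\le4\pi$, the area is $4\pi$. Volume convergence gives $\V(y_i,1)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
By Theorem \ref{cone}, there is $L=L(\epsilon)$ such that
\[
\V(y,t/L)\ge(1+L^{-1})\,\V(y,Lt)\quad\text{whenever }Lt\le s\text{ and }\V(y,t)\le1-\epsilon .
\]
Iterate this inequality and use the monotonicity of $\V$.
\end{proof}

\section{Exclusion of the half-plane}\label{half}

We keep the notation of Theorem \ref{cone} and assume that $Y$ is a point. The limit is then the half-plane $\{r\ge0\}$, with a multiple of the measure $r^2\,dz\,dr$. We work in balls of radius $1/2$ whose centres converge to $(z,r)=(0,1)$, and preimages under $u$ are taken in these balls. All statements are for large $i$.

\subsection{A good set}

Choose $\lambda=\lambda_i\to\infty$ with $\lambda\|h\|_{L^2}\to0$. For a base point $x_0$, let
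\[
D(x)=\inf\int_\gamma(1+\lambda\M h),\qquad G=\{D<\delta\},
\]
where $\gamma$ runs over the paths from $x_0$ to $x$, and $\delta>0$ is small and independent of $i$. Then $|\nabla D|\le1+\lambda\M h$. By the maximal theorem and the segment inequality, we can choose $x_0\to(0,1)$ so that $\M h(x_0)\le1$, $(g^{ab}(x_0))\to\operatorname{diag}(1,4)$, and
\begin{equation}\label{D}
D-d(x_0,\cdot)\to0\quad\text{in }L^1 .
\end{equation}

Let $x\in G$, and join it to $x_0$ by a path of weighted length less than $\delta$. Either the path crosses $B_t(x)$ or $x_0\in B_t(x)$. In both cases $t\fint_{B_t(x)}|\nabla^2u|\lesssim t+\lambda^{-1}$. The Poincar\'e inequality along a chain of balls shows that the mean of $g^{ab}$ on $B_t(x)$ is within $C(\delta+t)$ of $g^{ab}(x_0)$.

It follows that for any $x_i\in G$ and $t_i\to0$, the blow-up at $(x_i,t_i)$ is $\R^2\times Z$, and $u$ blows up to linear coordinates on $\R^2$ with uniformly nondegenerate Gram matrix. By Theorem \ref{two}, $Z\in\mathcal F$.

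At $x_0$, the factor $Z$ is a point if $t_i\to0$ slowly, and it is $\R^2$ if $t_i\to0$ fast. By continuity in the scale, we can choose $\rho=\rho_i\to0$ for which it is a circle or a flat torus $Z_0$ of diameter one. This choice does not depend on $\delta$.

The next lemma is in the spirit of the product lemma of Kapovitch and Wilking \cite{KW}. Here the exceptional set has to be small in capacity, and not only in measure.

\begin{lemm}\label{shape}
Let $\epsilon_1>0$ be small. If $\delta$ is small enough, the factor $Z$ of every blow-up at points of $G$ and at scale $\rho$ is $\epsilon_1$-close to $Z_0$. Moreover,
\begin{equation}\label{conf}
d(x,y)\lesssim|u(x)-u(y)|+\rho\qquad\text{for }x\in G\text{ and all }y .
\end{equation}
\end{lemm}

\begin{proof}
We first prove \eqref{conf} at points $x\in G$ at which $\diam Z\le2$. Consider the statement
\[
d(x,y)\le C|u(x)-u(y)|+t\quad\text{for all }y\in B_{10t}(x).
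\]
It holds for $t=3\rho$. If it holds at a small scale $t$, the factor $Z$ at that scale is connected and so has radius at most one. The statement then holds at scale $2t$. At definite scales it follows from the form of the limit map $u$. This gives \eqref{conf}.

Let $\phi\ge0$ be a bump function on $\R^2$, and set $\phi_s=\phi((u-s)/\rho)$. For a Lipschitz function $\psi$, let
\[
\zeta(s)=\Big(\int\phi_s\Big)^{-2}\iint\psi\big(d(y,y')/\rho\big)\,\phi_s(y)\phi_s(y').
\]
For $x$ as above and $s=u(x)$, the support of $\phi_s$ lies in $B=B_{C\rho}(x)$, and $\zeta(s)$ converges to the mean of $\psi\circ d$ on $Z\times Z$.

Let $V$ be the constant linear combination of $X^1,X^2$ for which $V(u^b)$ has mean $\delta^b_a$ on $B$. Then $\dv V=0$, and the Poincar\'e inequality gives
\[
\fint_B|V\phi_s+\partial_{s_a}\phi_s|\lesssim\fint_{2B}|\nabla^2u| .
\]
The derivative of $d(y,y')$ along $(V,V)$ is bounded by the integral of $|\nabla V|$ over a segment from $y$ to $y'$. Integration by parts and the segment inequality therefore give
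\[
|\nabla\zeta|(u(x))\lesssim\fint_{4B}|\nabla^2u|\lesssim1+\M h(x).
\]

Now follow a path of weighted length less than $\delta$ from $x_0$. As long as $Z$ stays $\epsilon_1$-close to $Z_0$, each $\zeta$ changes by at most $C_\psi\delta$. By Lemma \ref{law} and compactness, finitely many $\psi$ suffice to conclude that $Z$ is $\epsilon_1/2$-close to $Z_0$, provided $\delta$ is small. Points at distance $O(\rho)$ have the same blow-up, so the lemma follows by continuity along the path.
\end{proof}

\subsection{An almost harmonic one-form along the fibres}

\begin{prop}\label{form}
For small $\delta$, there are a cover of $G$ with boundedly many sheets and a one-form $\alpha$ on it such that $|\alpha|\le C$, $\dv\alpha=0$, and
\[
\int_{\{D\le\delta/2\}}|d\alpha|^2+\sum_a\alpha(X^a)^2\to0,\qquad
\liminf\int_{G\cap B_{\delta/16}(x_0)}|\alpha|^2>0 .
\]
\end{prop}

\begin{proof}
In Steps 1--3 we rescale the metric and $u$ so that $\rho=1$. By \eqref{conf}, preimages of discs near $u(G)$ are comparable to balls. A \emph{local norm} is a normalized $L^2$ norm on such a set of bounded size, which may be enlarged on the right side of an inequality.

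Fix a periodic triangulation of $\R^2$ with edges of length at most one. Fix a periodic smooth partition of unity $\psi_j$ subordinate to the open stars of the vertices. The Whitney forms of the edges are $W_{jk}=\psi_jd\psi_k-\psi_kd\psi_j$. They satisfy $d\psi_j=\sum_kW_{kj}$ and $dW_{jk}=W_T-W_{T'}$. Here $T,T'$ are the triangles adjacent to the edge, and $W_T$ is a two-form supported in $T$ with integral one. We use the same symbols for the pull-backs by $u$.

\emph{Step 1: a reference form.} A \emph{character} of $Z$ is a nonconstant harmonic map $t:Z\to\R/\mathbb Z$, taken modulo constants. Choose $\tau$ so that $Z_0$ has characters with $|dt|<\tau$ and none with $|dt|=\tau$. If $\epsilon_1$ is small, the number of characters with $|dt|<\tau$ is the same for all $Z$ in Lemma \ref{shape}.

For each vertex $j$ within a large fixed distance of $u(G)$, transplant these characters to a large ball over $j$ and mollify. We obtain circle valued maps with bounded gradient and Laplacian. For nearby vertices, the two families agree up to a unique bijection, additive constants and errors $o(1)$. These bijections define a finite cover, on which we work from now on.

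On this cover we have maps $t_j$, and small real functions $f_{kj}=-f_{jk}$ which differ from $t_k-t_j$ by constants. In particular $c_{kjl}=f_{kj}-f_{kl}-f_{lj}$ is constant. Following the usual \v Cech--de Rham construction, set
\[
\alpha_0=\sum_k\psi_k\,dt_k+\sum_{j,k}\psi_jf_{kj}\,d\psi_k .
\]
This form is bounded, and near a vertex $l$ it equals
\[
dt_l+d\Big(\sum_k\psi_kf_{kl}\Big)+\sum_{j<k}c_{kjl}W_{jk}.
\]

\emph{Step 2: minimization.} Let $\mathcal J$ be the set of vertices within distance $10$ of $u(G)$. Consider forms $\beta=df+\xi$, where $f\in H^1$ is supported in $\bigcup_{j\in\mathcal J}\operatorname{supp}\psi_j$, and $\xi$ is a linear combination of the $W_{jk}$ with $j\in\mathcal J$.

Each $\psi_j$ equals one on a small disc about $j$. By moving multiples of $d\psi_j$ from $df$ to $\xi$, we may assume that $f$ has mean zero over each of these discs. We claim that then, in local norms,
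\begin{equation}\label{korn}
\|f\|+|\text{coefficients of }\xi|\lesssim\|\beta\| .
\end{equation}
Write $d\beta=F(u)\,du^1\wedge du^2$, which is a combination of the $W_T$. Then
\begin{equation}\label{curl}
F(u)\det(g^{ab})=X^1(\beta(X^2))-X^2(\beta(X^1))-\beta([X^1,X^2]).
\end{equation}
Test this with the density of $W_T$ and use $\dv X^a=0$. It follows that the coefficients of $d\xi$ are $O(\|\beta\|)$. So locally $\xi=d\sigma+O(\|\beta\|)$, with $\sigma=\sum\sigma_j\psi_j$. By the Poincar\'e inequality, $f+\sigma$ is within $O(\|\beta\|)$ of a constant. By the normalization of $f$, each $\sigma_j$ is within $O(\|\beta\|)$ of that constant. This proves \eqref{korn}.

Let $\alpha=\alpha_0+\beta$ have the least $L^2$ norm. Put $\varpi=e^{-\epsilon|u-s|}$, with $s$ near $u(G)$ and $\epsilon$ small and fixed. Use the variation obtained by multiplying $f$ by $\varpi$, and each coefficient of $\xi$ by the value of the weight at a vertex of its edge. It differs from $\varpi\beta$ by $O(\epsilon\varpi)$ times the quantities in \eqref{korn}. Hence $\int\varpi|\beta|^2\lesssim\int\varpi$. Volumes grow at most polynomially, so the local norms of $\alpha$ are bounded.

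Locally, $\alpha=dt_l+df'+\xi'$ with bounded $\xi'$. Over the $8$-neighbourhood of $u(G)$ we have $\dv\alpha=0$, so $\Delta f'$ is bounded. Therefore $|\alpha|\le C$ over the $7$-neighbourhood. In any blow-up, the mean of $\langle\alpha,dt\rangle$ over $Z$ is $|dt|^2$. So the local norms of $\alpha$ are also bounded below. By \eqref{D}, $G$ has almost full measure in $B_{\delta/8}(x_0)$, and the last assertion of the proposition follows.

\emph{Step 3: decay.} Let $\Omega$ be the $5$-neighbourhood of $u(G)$. Write $H^a=\alpha(X^a)$ and $d\alpha=F(u)\,du^1\wedge du^2$. For $s\in\Omega$ let
\[
e(s)=\Big(\fint_{u^{-1}B_1(s)}|H|^2\Big)^{1/2}+\sup_{B_1(s)}|F|,
\]
taking the maximum over the sheets. Then $e\le C$. Let $\tilde h=\rho h$ be the rescaled error in \eqref{h}. We claim that there are $L$ and $C$ such that
\begin{equation}\label{decay}
e(s)\le\frac12\sup_{B_L(s)}e+C\Big(\fint_{u^{-1}B_L(s)}\tilde h^2\Big)^{1/2}\qquad\text{if }B_L(s)\subset\Omega .
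\end{equation}

The fields $X^a$ and $\alpha$ are divergence free, and hence so is their bracket. Taking the divergence of $dH^a=\nabla_{X^a}\alpha+\nabla^2u^a(\alpha)-\iota_{X^a}d\alpha$, we obtain
\begin{equation}\label{H}
\Delta H^a=\dv\big(2\nabla^2u^a(\alpha)-\iota_{X^a}d\alpha\big).
\end{equation}
By \eqref{h}, $\nabla^2u^a(\alpha)$ is a constant multiple of $\alpha$, up to an error $O(\tilde h)+o(1)|H|$. That multiple has no divergence. Similarly, $\alpha([X^1,X^2])=O(\tilde h)+o(1)|H|$.

Suppose that \eqref{decay} fails along a sequence with $L\to\infty$ and $C=L^{10}$, and divide $H$ and $F$ by $e(s)$. The errors just described tend to zero in $L^2_{loc}$. By \eqref{H} and Rellich's theorem, $H$ converges strongly in $L^2_{loc}$. Since $F$ lies locally in a finite dimensional space, it converges smoothly. The limit $(H,F)$ on $\R^2\times Z$ is nonzero and has bounded local norms.

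In the limit, $\Delta H^a$ depends only on the $\R^2$ variable. So $H^a$ minus its mean over $Z$ is a bounded harmonic function, and it vanishes. Thus $H$ is a vector field on $\R^2$. Let $\vartheta$ be the dual one-form. The equations of the minimizer show that $\vartheta$ is coclosed and orthogonal to all $W_{jk}$. Identity \eqref{curl}, applied to $\alpha$, shows that $d\vartheta=F\,ds^1\wedge ds^2$. By Lemma \ref{whit}, $H=0$ and $F=0$. This contradiction proves \eqref{decay}.

\emph{Step 4: conclusion.} We return to the original metric, multiplying $\alpha$ by $\rho$ so that its pointwise norm is unchanged. It suffices to show that $e/\rho\to0$ in $L^2(\{D\le\delta/2\})$. For $x$ in this set, let $k\rho$ be the distance from $u(x)$ to $\partial\Omega$. Iterating \eqref{decay} and using volume comparison, we obtain
\[
\frac{e(u(x))}\rho\lesssim\frac{2^{-k/L}}\rho+\sum_{m\ge1}2^{-m/2}\Big(\fint_{B_{Cm\rho}(x)}h^2\Big)^{1/2}.
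\]
The $L^2$ norm of the sum is $O(\|h\|_{L^2})$.

Over a nearest point of $\partial\Omega$ there is a ball of radius $c\rho$ which is disjoint from $G$. By \eqref{conf}, it lies in $B_{Ck\rho}(x)$. On this ball $D\ge D(x)+\delta/2$, so the Poincar\'e inequality gives
\[
\delta\lesssim\rho k^5\big(1+\lambda\M\M h(x)\big).
\]
If $\rho k^5\le c\delta$, then $2^{-k/L}/\rho\lesssim\delta^{-1}\lambda\M\M h(x)$, which tends to zero in $L^2$. Otherwise $k\ge(c\delta/\rho)^{1/5}$, and $2^{-k/L}/\rho$ tends to zero uniformly.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{cone}}

Let $\eta$ be a Lipschitz function of $D$ which equals $1$ for $D\le\delta/4$ and $0$ for $D\ge\delta/2$. By \eqref{D} and the bound on $\nabla D$, we have $\eta\to1$ in $H^1(B_{\delta/8}(x_0))$. On this ball the form $\beta=\eta\alpha$ is bounded, and $d\beta$, $\dv\beta$ and $\beta(X^a)$ tend to zero in $L^2$. By \eqref{gaff}, $\nabla\beta$ is bounded in $L^2_{loc}$. Quadratic expressions in $\beta$ will be summed over the sheets. Let $E(z,r)\not\equiv0$ be the weak limit of $|\beta|^2$.

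For $f=z$ or $f=r$, we have, in the sense of distributions on the base,
\[
\tfrac12\langle\nabla f,\nabla|\beta|^2\rangle=(\nabla_{\nabla f}\beta)(\beta)=(\nabla_\beta\beta)(\nabla f)+o(1)=-\nabla^2f(\beta,\beta)+o(1).
\]
By \eqref{h}, $\nabla^2z\to0$ and $\nabla^2r-(g-dz^2-dr^2)/r\to0$ in $L^2$. Hence $\partial_zE=0$ and $\partial_rE=-2E/r$. So $E=cr^{-2}$ with $c>0$.

Let $Q=-(dr\otimes\beta+\beta\otimes dr)/r$. The same identities show that $\langle\nabla\beta,Q\rangle$ and $|Q|^2$ both converge weakly to $2E/r^2$. We have $|\nabla\beta|^2\ge2\langle\nabla\beta,Q\rangle-|Q|^2$. For a test function $\phi(z,r)\ge0$, the Bochner formula and $\Ric\ge0$ therefore give
\[
\int\phi\,\frac{2E}{r^2}\le\liminf\int\phi|\nabla\beta|^2\le\lim\frac12\int|\beta|^2\Delta\phi
=\frac12\int\phi\Big(\partial_r^2+\frac2r\partial_r\Big)E=\int\phi\,\frac E{r^2}.
\]
This is a contradiction, so $Y$ is not a point. \qed

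\section{Topological estimates}\label{top}

\subsection{Proof of Theorem \ref{betti}}

For $U\subset U'$, let $\rk(U,U')$ be the rank of $H_*(U)\to H_*(U')$. Set $b(x,r)=\rk(B_r(x),B_{2000r}(x))$. We use Gromov's covering lemma \cite{Gr,Ab} in the following form, which includes the volume comparison bound on the number of balls. If $U$ lies in a ball of radius $s$, and $U_t$ is its $t$-neighbourhood with $t\le s$, then
\begin{equation}\label{gromov}
\rk(U,U_t)\le C(s/t)^{20}\sup\{b(y,t'):y\in U,\ t'\le t\}.
\end{equation}

We choose universal constants in the following order: $\epsilon$ small, $\delta\le\epsilon$ small, $\Lambda$ large, $p$ large. Let
\[
K=\sup_{x,r}\ b(x,r)\,\V(x,\Lambda r)^p .
\]
This is finite by \eqref{gromov}, since small balls of $M$ are contractible. We show that $K\le1$. The theorem then follows on taking $r=2\diam M$.

Fix $x$ and $r$, and let $\theta=\V(x,\Lambda r)$. If $\theta\ge1-2\epsilon$, then $b(x,r)=1$ by (F4). So it suffices to prove that
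\begin{equation}\label{goal}
b(x,r)\le\tfrac12K\theta^{-p}\qquad\text{if }\theta<1-2\epsilon .
\end{equation}

\emph{Step 1: the centre.} Let $s(y)=\sup\{s\le r:\V(y,s)\ge(1+\delta)\theta\}$. This function is bounded below on $M$. Starting from $x$, replace the current point $y$ by a point of $B_{100s(y)}(y)$ at which $s<s(y)/2$, as long as this is possible. We arrive at $x'\in B_{200r}(x)$ such that $s\ge s_*/2$ on $B_{100s_*}(x')$, where $s_*=s(x')$. From now on, balls with no indicated centre are centred at $x'$. By \eqref{gromov} with $t=s_*/(2\Lambda)$,
\begin{equation}\label{inner}
\rk(B_{16s_*},B_{17s_*})\le C\Lambda^{20}(1+\delta)^{-p}K\theta^{-p}.
\end{equation}
If $s_*=r$, then $x'=x$ and \eqref{goal} follows for large $p$. So assume that $s_*<r$.

Consider the radii $s_j=2^j\cdot16s_*$, $j\ge0$, with $s_j\le201r$. For large $\Lambda$ we have $(1-\delta)\theta\le\V(x',s)\le(1+\delta)\theta$ when $s_*<s\le\Lambda r$. Thus we may choose $\eta_j>0$ with
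\[
\frac{\V(x',s_j/8)}{\V(x',16s_j)}-1\le\eta_j\le3\delta,\qquad\sum_j\eta_j\le C\delta .
\]

\emph{Step 2: volume in an annulus.} Write $s=s_j$ and $\eta=\eta_j$. By comparison in polar coordinates, the minimizing geodesics from $x'$ of length $8s$ cover all of $B_{5s}$ except for a fraction $C\eta$ of its volume. Hence every $y$ with $s/4\le d(x',y)\le4s$ is within $C\eta^{1/4}s$ of such a geodesic. Apply Theorem \ref{growth} at a nearest point of that geodesic. With $\mu=\gamma/9$ and $\delta$ small, we obtain
\begin{equation}\label{gain}
\V(y,\eta^{1/8}s)\ge\min\{1-2\epsilon,\ \eta^{-\mu}\theta\}.
\end{equation}

Let $I(s)$ be the image of $H_*(B_s)$ in $H_*(B_{2000r}(x))$, and set $n_j=\dim I(2s)-\dim I(s)$. We estimate $n_j$ according to which term attains the minimum in \eqref{gain}.

\emph{Step 3: the case $\eta^{-\mu}\theta\ge1-2\epsilon$.} We show that $n_j=0$. Let $t=\eta^{1/6}s$ and $f=d(x',\cdot)$. By (F4) and the almost splitting theorem, every ball of radius $Ct$ centred in $\{s/2\le f\le3s\}$ is $\Psi t$-close to a Euclidean ball, with $f$ being $\Psi t$-close to a coordinate function. Its subballs are contractible in their doubles.

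Take a cycle in $B_{2s}$ and subdivide it finely. Move each vertex $y$ a distance $t\chi(f(y)/s)$ along a minimizing geodesic towards $x'$. Here $\chi$ is Lipschitz, vanishes below $0.8$ and equals one above $0.9$. The new vertices of each simplex are within $\Psi t$ of one another. By local contractibility and induction on the dimension, we can fill in new simplices of diameter $\Psi t$, and a homotopy whose prisms have diameter $O(t)$. Simplices with no moved vertex are kept.

This operation lowers the maximum of $f$ on the cycle by at least $t/2$, as long as that maximum exceeds $0.95s$. Repeating it, we move the cycle into $B_s$ within $B_{3s}$.

\emph{Step 4: the case $\eta^{-\mu}\theta<1-2\epsilon$.} Let $U=\{0.6s<f<2s\}$, $U'=\{0.6s<f<0.7s\}$ and $t=\eta^{1/8}s/\Lambda$. By excision, $n_j$ is at most the rank of
\[
H_*(U,U')\to H_*(U_t,U'_t)\to H_*(U_{2t},U'_{2t}).
\]
A class whose boundary vanishes in $U_t'$ comes from $H_*(U_t)$. Therefore, by \eqref{gromov} and \eqref{gain},
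\[
n_j\le\rk(U',U'_t)+\rk(U_t,U_{2t})\le C\Lambda^{20}\eta_j^{\mu p-5/2}K\theta^{-p}.
\]

Since $B_r(x)\subset B_{201r}$, adding these estimates to \eqref{inner} gives
\[
b(x,r)\le C\Lambda^{20}\Big((1+\delta)^{-p}+\sum_j\eta_j^{\mu p-5/2}\Big)K\theta^{-p}.
\]
Recall that $\eta_j\le3\delta<1$ and $\sum\eta_j\le C\delta$. For large $p$ we obtain \eqref{goal}. \qed

\subsection{A diameter estimate}

\begin{prop}\label{diam}
If a closed oriented four-manifold satisfies \eqref{eqn}, then $\diam M\le C/\kappa$.
\end{prop}

\begin{proof}
Let $L=\diam M$. We have $\Vol M=\kappa\le4\pi^2$, so we may assume that $L$ is large.

We first show that for each $\epsilon>0$ there is $c_\epsilon>0$ such that
\begin{equation}\label{large}
\Vol(E)\le\epsilon\kappa,\qquad E:=\{R\le c_\epsilon L^2\}.
\end{equation}
Use polar coordinates at a point, and let $\ell$ be the cut time in a given direction. The second variation formula gives $\int_{aL}^{\ell-aL}\lambda_1\le6/(aL)$ when $\ell\ge2aL$. The Jacobian $j$ satisfies $j(t)\le4t^{-1}\int_0^\ell j$. So the integral of $\lambda_1$ over $\{aL\le t\le\ell-aL\}$ is at most $24\kappa/(aL)^2$.

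The complement of this set has volume $O(\sqrt a\,\kappa)$. For $t\ge\sqrt aL$ this follows from the bound on $j$. For the ball $\{t\le\sqrt aL\}$ it follows from the same bound at a point at distance at least $L/2$. Choose $a$ small. Since $\lambda_1R\ge12$ by \eqref{alg}, we obtain \eqref{large}.

For small $\epsilon$, the set $\Omega=\{\M1_E\le\sqrt\epsilon\}$ has volume at least $\kappa/2$. We claim that there are universal $\epsilon$ and $C_0$ such that, for $x\in\Omega$ and $r\ge C_0/L$, the ball $B_r(x)$ is covered by $1000$ balls of radius $r/200$.

Otherwise, take a sequence of counterexamples with $\epsilon\to0$ and $c_\epsilon L^2r^2\to\infty$, and rescale so that $r=1$. Then $R\to\infty$ in measure on bounded sets. The limit is neither a point nor a one-manifold, possibly with boundary. By \cite{CC2,KL}, it has a tangent cone $\R^k$ with $k\ge2$. Hence some ball of definite size carries a splitting map to $\R^2$. The Bochner formula and \eqref{alg} bound $R$ on a definite fraction of this ball, which is a contradiction.

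By the claim, $\Omega\cap B_r(x)$ is covered by $1000$ balls of radius $r/100$ centred in $\Omega$. Iterating down to a radius $r$ comparable to $1/L$, we find
\[
\kappa\lesssim(L/r)^{3/2}r^4\lesssim1/L .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Passing to the orientation cover doubles $\kappa$, preserves positivity of the Yamabe constant, and does not decrease the Betti numbers. So we may assume that $M$ is oriented. By \cite{CGY1,CGY2}, we may also assume that $g$ solves \eqref{eqn}. Proposition \ref{diam} gives $\diam(M)^4/\Vol(M)\le C\kappa^{-5}$. The bound on the Betti numbers now follows from Theorem \ref{betti}, and the bound on the Weyl energy from \eqref{CGB}. \qed

\appendix
\section{Calculus lemmas}\label{app}

\begin{lemm}\label{law}
On the compact family of circles and flat two-tori with diameter in $[1/2,2]$, the law of the distance between two independent uniform points depends continuously on the space, and determines it up to isometry.
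\end{lemm}

\begin{proof}
Continuity is clear. For a circle the law is uniform on $[0,\diam]$. For a torus, the distribution function at $t$ is the fraction of the Voronoi cell which lies in the disc of radius $t$. For small $t$ it equals $\pi t^2/\mathrm{Area}$, and this determines the area. Let $v_1,v_2$ be a reduced basis of the lattice. The first two pairs of circular caps are removed from the disc at $t=|v_1|/2$ and $t=|v_2|/2$, so these lengths are determined as well. The area and the two lengths determine the lattice.
\end{proof}

\begin{lemm}\label{whit}
Give $\R^2$ a constant metric, and let $W_{jk},W_T$ be as in Proposition \ref{form}. Let $\vartheta$ be a coclosed one-form whose $L^2$ norms on unit discs are bounded. If $\vartheta$ is orthogonal to every $W_{jk}$ and $d\vartheta=\sum c_TW_T$, then $\vartheta=0$.
\end{lemm}

\begin{proof}
Write $\vartheta=*df$. Orthogonality gives $\int f\,dW_{jk}=0$, so $\int fW_T$ does not depend on $T$. After subtracting a constant from $f$, it is zero. By the Poincar\'e inequality, the local norms of $f$ are then bounded by those of $df$. The same is true of $|c_T|$.

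Let $\varpi(s)=e^{-\epsilon|s|}$, and let $\varpi_T$ be its value at a point of $T$. Testing the equation $d{*}df=\sum c_TW_T$ with $\varpi f$, we obtain
\[
\int\varpi|df|^2\le\int|f||df||d\varpi|+\sum_T\Big|c_T\int(\varpi-\varpi_T)fW_T\Big|\le C\epsilon\int\varpi|df|^2 .
\]
For small $\epsilon$ this gives $df=0$.
\end{proof}

\end{document}
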